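# Beyond 4/3: systoles and kissing numbers of hyperbolic surfaces, and the girth of regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed hyperbolic surfaces of arbitrarily large genus $g$ with systole at least $(4/3+\varepsilon)\log g$ and with at least $g^{4/3+\varepsilon}$ systoles, where $\varepsilon>0$ is absolute. This improves the constant of Buser and Sarnak and disproves both $4/3$ conjectures of Schmutz Schaller. The same method improves the constant $4/3$ for the girth of regular graphs, and the Lazebnik–Ustimenko–Woldar exponent for Turán numbers of long even cycles.

## 1. Introduction

For a closed orientable hyperbolic surface $S$ of genus $g$, let $\operatorname{sys}(S)$ be the length of a shortest closed geodesic. Let $\operatorname{Kiss}(S)$ be the number of unoriented closed geodesics of that length.

An area argument gives $\operatorname{sys}(S)\le 2\log(4g-2)$. Buser and Sarnak [BS] constructed arithmetic surfaces with $\operatorname{sys}(S)\ge\frac43\log g-O(1)$. Katz, Schaps and Vishne [KSV] extended this to general principal congruence towers, and Makisumi [Mak] showed that $4/3$ is optimal for such towers. If surfaces are required in every large genus, the best known constant is $1$ [Cai].

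Schmutz Schaller [SS1] constructed surfaces with $\operatorname{Kiss}(S)\ge g^{4/3-o(1)}$, and Parlier [Pa] proved that $\operatorname{Kiss}(S)=O(g^2/\log g)$. Schmutz Schaller [SS2] conjectured that $4/3$ is the truth in both problems. In the form given in [Pa, Conjectures 1.1 and 1.2], the conjectures say that
$$\operatorname{sys}(S)\le \tfrac43\log g+O(1),\qquad \operatorname{Kiss}(S)=O(g^{4/3}).\tag{1}$$
Aougab, Gaster and Miller [AGM] recently improved Parlier's bound for surfaces with suitable systolic pants decompositions. They record $4/3$ as the best known and the expected value in both problems.

We show that both conjectures fail, on the same surfaces.

**Theorem A.** There are $\varepsilon>0$ and closed orientable arithmetic hyperbolic surfaces $S_i$ of genus $g_i\to\infty$ such that
$$\operatorname{sys}(S_i)\ge\left(\tfrac43+\varepsilon\right)\log g_i\qquad\text{and}\qquad \operatorname{Kiss}(S_i)\ge g_i^{4/3+\varepsilon}.$$

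The recent preprint arXiv:2611.24824 announces a proof, in large genus, of a conjecture in this area. I have not been able to consult its precise statement. Theorem A is incompatible with either bound in (1) holding for all surfaces of large genus.

The same barrier occurs for graphs. The best known $(\ell+1)$-regular graphs on $v$ vertices have girth $(\frac43+o(1))\log_\ell v$, by Weiss [We], Lubotzky–Phillips–Sarnak [LPS], Margulis [Mar] and Morgenstern [Mo]. For large fixed $j$, the best known lower bound for $\operatorname{ex}(v,\{C_3,\dots,C_{2j}\})$ is due to Lazebnik, Ustimenko and Woldar [LUW]. It has order $v^{1+2/(3j-3)}$ for odd $j$ and $v^{1+2/(3j-2)}$ for even $j$.

**Theorem B.** There are absolute constants $\varepsilon>0$ and $h_0$ with the following property. For every prime $\ell$ and every integer $h\ge h_0$, there is an $(\ell+1)$-regular bipartite graph of girth at least $h$ with at most $\ell^{(3/4-\varepsilon)h}$ vertices.

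**Corollary C.** There is an absolute $\varepsilon>0$ such that:

1. For every prime $\ell$ there are $(\ell+1)$-regular graphs with $v\to\infty$ vertices and girth at least $(\frac43+\varepsilon)\log_\ell v$. This includes cubic graphs.
2. For all large $j$ and all $v\ge v_0(j)$, we have $\operatorname{ex}(v,\{C_3,\dots,C_{2j}\})\ge v^{1+(2/3+\varepsilon)/j}$.

The constants $\varepsilon$ are effective but extremely small, and we do not optimize them.

### The idea

A principal congruence subgroup whose level has norm $Q$ has index about $Q^3$, and its nontrivial traces have size at least about $Q^2$. This is the source of $4/3$.

Suppose the level has $\omega$ coprime factors, and allow an element to be $+1$ or $-1$ modulo each factor independently. The index drops by a factor $2^\omega$. However, the traces now occupy $2^\omega$ residue classes, so one expects the smallest trace to drop by $2^\omega$ too, which is a net loss.

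Proposition 3 arranges these classes so that the smallest trace drops by only about $2^{\omega/6}$. It uses a projection in a Galois group algebra that collapses the $2^\omega$ classes to very few. Working in fields of growing degree with many split primes then makes $2^\omega$ a fixed power of the genus.

The use of Golod–Shafarevich towers with split primes to turn a factor $2^\omega$ into a power comes from OpenAI's disproof of the unit distance conjecture, as presented in [A+]. The projection is modelled on products of parity-check codes, in which a symbol has many disjoint recovery sets. The trace congruence is that of [BS, KSV]. Our systoles have trace $2-x^2$, as in Schmutz Schaller's work on principal congruence subgroups.

## 2. Two lemmas

Throughout, $k$ is a totally real field of degree $d$, with discriminant $D$ and ring of integers $\mathbb Z_k$. We embed $k$ in $\mathbb R^d$ by its real embeddings, $y\mapsto(y_1,\dots,y_d)$. We write $\operatorname{Nm}$ for the absolute norm. A *box* is a product of $d$ bounded intervals.

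**Lemma 1.** Let $\mathfrak a$ be a fractional ideal of $k$. A box of volume at least $128^dD\operatorname{Nm}\mathfrak a$ meets every translate of $\mathfrak a$ in $\mathbb R^d$.

*Proof.* Rescale the coordinates so that the box has all sides $2$, and let $L$ be the image of $\mathfrak a$. The dual lattice of $\mathfrak a$ is a fractional ideal of norm $(D\operatorname{Nm}\mathfrak a)^{-1}$. Hence every nonzero $\xi\in L^*$ satisfies $\prod|\xi_i|\ge64^d$. In particular, each half-open unit cube contains at most one point of $L^*$.

Let $f(y)=\prod\max(0,1-|y_i|)$. Then $\hat f(0)=1$, and for nonzero $\xi\in L^*$,
$$0\le \hat f(\xi)\le\prod_i\max(1,|\xi_i|)^{-2}\le 8^{-d}\prod_i\max(1,|\xi_i|)^{-3/2}.$$
Summing over unit cubes gives
$$\sum_{\xi\ne0}\hat f(\xi)\le 8^{-d}\bigl(2+2\zeta(3/2)\bigr)^d<1.$$
By Poisson summation, the sum of $f$ over any translate of $L$ is positive. ∎

Let $\mathcal O$ be a maximal order in a quaternion algebra $B$ over $k$. The base ring may be $\mathbb Z_k$, or $\mathbb Z_k$ with one prime inverted. Write $\mathcal O^1$ for the group of elements of reduced norm one, and $\operatorname{tr}$ for the reduced trace.

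**Lemma 2.**

(i) If $\gamma\in\mathcal O^1$ and $\gamma\equiv\pm1 \pmod{\mathfrak a}$, then $\operatorname{tr}\gamma\equiv\pm2\pmod{\mathfrak a^2}$, with the same sign.

(ii) Let $\mathfrak m=\mathfrak m_0\mathfrak m_1\cdots\mathfrak m_j$ be a product of pairwise coprime ideals, with $\mathfrak m_1,\dots,\mathfrak m_j$ proper and prime to $2$. Suppose $B$ splits at the primes dividing $\mathfrak m$. Then
$$\{\gamma\in\mathcal O^1:\ \gamma\equiv1 \bmod \mathfrak m_0,\quad \gamma\equiv\pm1\bmod \mathfrak m_i\ \ (1\le i\le j)\},$$
with independent signs, is a normal subgroup of index at most $2^{-j}(\operatorname{Nm}\mathfrak m)^3$.

*Proof.* For (i), note that $\operatorname{nrd}(\gamma\mp1)=2\mp\operatorname{tr}\gamma$ lies in $\mathfrak a^2$. In (ii), the group is the preimage of a central subgroup of order $2^j$ in $\mathrm{SL}_2(\mathbb Z_k/\mathfrak m)$. The latter group has order at most $(\operatorname{Nm}\mathfrak m)^3$. ∎

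## 3. Many signs with no small solution

**Proposition 3.** There is an absolute constant $C_0$ such that, for every prime $\ell$ and every real $z\ge C_0$, there exist

- a totally real Galois extension $k/\mathbb Q$ of even degree $d\in[z,2z]$ in which $\ell$ splits completely,
- a positive integer $N\le C_0$ prime to $6\ell$,
- a factorization $N\mathbb Z_k=\mathfrak n_0\mathfrak n_1\cdots\mathfrak n_\omega$ into pairwise coprime proper ideals,
- an element $u\in\mathbb Z_k$ prime to $N$,

with the following properties.

(a) $\omega\ge1000d$ and $D\le2^{\omega/100}$.

(b) Put $\rho=2^{-\omega/(6d)}$. The only $y\in\mathbb Z_k$ satisfying
$$\|y\|_\infty\le\rho N^2,\qquad u^2y\equiv0 \bmod \mathfrak n_0^2,\qquad u^2y\equiv 0\text{ or }-4 \bmod\mathfrak n_i^2\ \ (1\le i\le\omega)\tag{2}$$
is $y=0$.

Since $2^\omega\le N^d$, we also have $\omega=O(d)$. Thus $\rho^{-1}$ and $D^{1/d}$ are bounded by absolute constants.

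*Proof.* Put $s=100$, let $b$ be the prime $1009$, and put $n=b^s$. Let $\nu$ be a large absolute constant, to be fixed at the end, and put $t=\lfloor\nu^2/8\rfloor$.

**Step 1: the fields.** Choose the following primes, all different from $\ell$ and otherwise as small as possible:

- a set $T'$ of $s+1$ primes congruent to $1$ modulo $b$;
- a set $T$ of $\nu$ primes congruent to $1$ modulo $4$;
- distinct primes $p_1,\dots,p_t$ congruent to $1$ modulo every prime in $T\cup T'$.

Let $N=p_1\cdots p_t$. Each $p_i$ exceeds $b$, and $N$ is bounded in terms of $\nu$ alone.

The compositum of the degree $b$ subfields of $\mathbb Q(\zeta_q)$, for $q\in T'$, is totally real with Galois group $(\mathbb Z/b)^{s+1}$. Let $E$ be the fixed field of a subgroup of order $b$ containing the Frobenius at $\ell$. Then $\operatorname{Gal}(E/\mathbb Q)\cong(\mathbb Z/b)^s$, and $\ell,p_1,\dots,p_t$ split completely in $E$.

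Next we use the tower construction of [A+, §2]. Let $\mathcal G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $T$. Its Frattini quotient corresponds to $\mathbb Q(\sqrt q:q\in T)$, so it has generator rank $\nu$. By Shafarevich's bound it has relation rank at most $\nu$ [Ko, Theorems 11.5 and 11.8].

Divide $\mathcal G$ by the closed normal subgroup generated by Frobenius elements at $\ell,p_1,\dots,p_t$. Those at the $p_i$ lie in the Frattini subgroup. The quotient therefore has generator rank at least $\nu-1$ and relation rank at most $\nu+t+1$. For large $\nu$ we have $\nu+t+1\le(\nu-1)^2/4$, so the quotient is infinite by the Golod–Shafarevich theorem.

An infinite pro-$2$ group has open normal subgroups of every index $m=2^j$. So for each such $m$ there is a totally real Galois field $F$ of degree $m$ in which $\ell,p_1,\dots,p_t$ split completely. Its ramification is tame, so its root discriminant is at most $\prod_{q\in T}q$.

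Given $z\ge2n$, choose $m\ge2$ with $d=nm\in[z,2z]$, and put $k=FE$. Since $m$ and $n$ are coprime, $k$ has degree $d$ and
$$G=\operatorname{Gal}(k/F)=H_1\times\dots\times H_s,\qquad H_j\cong\mathbb Z/b.$$
Root discriminants are submultiplicative in composita. By the prime number theorem for primes congruent to $1$ modulo $4$,
$$\delta:=D^{1/d}\le\exp(O(\nu\log\nu)),\tag{3}$$
uniformly in $\ell$ and $m$.

**Step 2: the ideals.** Let $\mathcal P$ be the set of the $tm$ primes of $F$ dividing $N$. For each $\mathfrak p\in\mathcal P$, fix a prime $\mathfrak P_{\mathfrak p}$ of $k$ above it. The group $G$ acts simply transitively on the primes above $\mathfrak p$. Hence the ideals
$$\mathfrak n_{\mathfrak p,j}=\prod_{\sigma\in H_j\setminus\{1\}}\sigma\mathfrak P_{\mathfrak p}\qquad(\mathfrak p\in\mathcal P,\ 1\le j\le s)$$
are pairwise coprime. These are $\mathfrak n_1,\dots,\mathfrak n_\omega$, so $\omega=stm$. Let $\mathfrak n_0$ be the product of the remaining primes dividing $N$.

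We have $\omega/d=st/n\asymp\nu^2$. Together with (3), this gives (a) for large $\nu$.

Choose $u\in\mathbb Z_F$ at random, uniformly among the invertible classes modulo $N^2$. For $\mathfrak p\mid p$ we have $\mathbb Z_F/\mathfrak p^2=\mathbb Z/p^2$. Choose $c_{\mathfrak p}\in\mathbb Z$ with $c_{\mathfrak p}\equiv4u^{-2}\pmod{\mathfrak p^2}$. The classes $c_{\mathfrak p}$ are independent, and each is uniform among the squares in $(\mathbb Z/p^2)^\times$. We show that (b) holds with positive probability.

**Step 3: a projection.** The group $G$ permutes the coordinates of $V=\mathbb R^d$ freely. Define
$$\Pi=\prod_{j=1}^s\Bigl(1-\frac1b\sum_{\sigma\in H_j}\sigma\Bigr).$$
This is an orthogonal projection of rank $r=m(b-1)^s\ge0.9d$. It kills every $H_j$-invariant vector, so
$$\Pi\Bigl(\sum_{\sigma\in H_j\setminus\{1\}}\sigma v\Bigr)=-\Pi v\qquad(v\in V).\tag{4}$$
The key point is that the right side does not depend on $j$.

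Let $\Lambda=\Pi\mathbb Z_k$. Since $n\Lambda\subset\mathbb Z_k$, the group $\Lambda$ is a lattice in $\Pi V$. The inner product on $\mathbb Z_k$ is the trace form, so the Gram determinant of $n\Lambda$ is a positive integer. Thus $\Lambda$ has covolume at least $n^{-r}$.

Choose $e_{\mathfrak p}\in\mathbb Z_k$ congruent to $1$ modulo $\mathfrak P_{\mathfrak p}^2$, and to $0$ modulo the square of every other prime dividing $N$.

Suppose $y\ne0$ satisfies (2). Then there are subsets $J_{\mathfrak p}\subset\{1,\dots,s\}$ with
$$y\equiv-\sum_{\mathfrak p\in\mathcal P}c_{\mathfrak p}\sum_{j\in J_{\mathfrak p}}\ \sum_{\sigma\in H_j\setminus\{1\}}\sigma e_{\mathfrak p}\pmod{N^2\mathbb Z_k}.$$
Put $w_{\mathfrak p}=|J_{\mathfrak p}|$. For any vector $w\in\{0,\dots,s\}^{\mathcal P}$, write
$$a_w=N^{-2}\sum_{\mathfrak p}w_{\mathfrak p}c_{\mathfrak p}e_{\mathfrak p},\qquad \Sigma_w=\{\mathfrak p:w_{\mathfrak p}\ne0\},\qquad P_w=\prod_{\mathfrak p\in\Sigma_w}|\mathbb Z_F/\mathfrak p|.$$
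By (4), $\Pi(y/N^2)\equiv\Pi a_w\pmod\Lambda$. Therefore, in the Euclidean metric,
$$\operatorname{dist}(\Pi a_w,\Lambda)\le\rho\sqrt d.\tag{5}$$
Also, $y/N^2$ is a nonzero element of $\prod_{\mathfrak p\in\Sigma_w}\mathfrak p^{-2}\mathbb Z_k$, which has norm $P_w^{-2n}$. Hence $\rho^d\ge P_w^{-2n}$, that is,
$$P_w\ge2^{\omega/(12n)}.\tag{6}$$
It suffices to find $u$ for which no $w$ satisfies both (5) and (6).

**Step 4: the probability of (5).** Fix $w$ and drop it from $\Sigma_w$ and $P_w$. Let $\mathfrak a=\prod_{\mathfrak p\in\Sigma}\mathfrak P_{\mathfrak p}^{-2}$, which has norm $P^{-2}$.

The group $\mathfrak a/\mathbb Z_k$ is the direct sum of the cyclic groups of order $p^2$ generated by the elements $N^{-2}e_{\mathfrak p}$, for $\mathfrak p\in\Sigma$. Each such $w_{\mathfrak p}$ is a unit modulo $p$, because $p>s$. The unit squares have density $(p-1)/(2p)\ge1/3$ in $\mathbb Z/p^2$. So $a_w$ is uniform on a subset of $\mathfrak a/\mathbb Z_k$ of density at least $3^{-|\Sigma|}$. At the cost of a factor $3^{|\Sigma|}$, we may replace $a_w$ by a uniform element $a$ of $\mathfrak a/\mathbb Z_k$.

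Let $\mu=64\delta P^{-2/d}$. By Lemma 1, the cube $[-\mu,\mu]^d$ contains a measurable fundamental domain for $\mathfrak a$. Let $v$ be uniform in this domain and independent of $a$. Then $a+v$ is uniform in $V/\mathbb Z_k$, so $\Pi(a+v)$ is uniform in $\Pi V/\Lambda$.

If $a$ satisfies (5), then $\Pi(a+v)$ is within $(\rho+\mu)\sqrt d$ of $\Lambda$. An $r$-dimensional ball of this radius has volume at most
$$(2\pi ed/r)^{r/2}(\rho+\mu)^r\le\bigl(5(\rho+\mu)\bigr)^r.$$
Put $K=325n\delta$, so that $5n(\rho+\mu)\le K\max(\rho,P^{-2/d})$. Using the covolume bound and $0.9d\le r\le d$, we obtain
$$\Pr[(5)]\le3^{|\Sigma|}\bigl(5n(\rho+\mu)\bigr)^r\le3^{|\Sigma|}K^d\bigl(\rho^{0.9d}+P^{-1.8}\bigr).$$

**Step 5: the union bound.** We have $\rho^{0.9d}=2^{-0.15\omega}$ and
$$\sum_w3^{|\Sigma_w|}=(1+3s)^{tm}=301^{\omega/100}\le2^{0.1\omega}.$$
Under (6) we have $P_w^{-1.8}\le2^{-\omega/(40n)}P_w^{-3/2}$. Moreover,
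$$\sum_w3^{|\Sigma_w|}P_w^{-3/2}=\prod_{p\mid N}(1+300p^{-3/2})^m\le\exp\bigl(300\zeta(3/2)m\bigr)\le2^d.$$
So (b) fails with probability at most
$$K^d\,2^{-\omega/20}+(2K)^d\,2^{-\omega/(40n)}.$$
Here $n$ is fixed, $\log K=O(\nu\log\nu)$ by (3), and $\omega/d\asymp\nu^2$. For a sufficiently large absolute $\nu$, the bound is less than $1$ for all $\ell$ and $m$. Fix such a $\nu$, and take $C_0$ larger than $2n$ and all possible values of $N$. ∎

## 4. Proof of Theorem A

Apply Proposition 3 with any fixed $\ell$, and let $d\to\infty$. All implied constants are absolute. We regard $k$ as a subfield of $\mathbb R$ by its first embedding.

### 4.1. The surface

Let $M$ be a power of $3$ with
$$2\rho^{-1/2}\le M<6\rho^{-1/2}.$$
Then $M=O(1)$ and $M^d\le6^d2^{\omega/12}$.

Fix a prime $\mathfrak r$ of $k$ above $2$. Choose $\xi\in\mathbb Z_k/\mathfrak r$ such that $Z^2-\xi Z+1$ is irreducible. For example, take the trace of a norm-one element other than $1$ in the quadratic extension of the residue field. Since the characteristic is $2$, we have $\xi\ne0$.

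The congruences
$$Mx\equiv Nu \pmod{N^3},\qquad x\equiv2\pmod{M^2},\qquad x\equiv\xi\pmod{\mathfrak r}$$
define a coset of $N^3M^2\mathfrak r$ in $\mathbb Z_k$. Put $X=(512N^3M^2)^dD$. Since $\operatorname{Nm}\mathfrak r\le2^d$, Lemma 1 gives a solution with
$$X\le x=x_1\le2X,\qquad 1\le x_i\le\tfrac32\quad(2\le i\le d).$$
In particular $\log x\asymp d$. Write $x=Nq$. Then $q\in\mathbb Z_k$ and $qM\equiv u\pmod{N^2}$, and $q,N,M,\mathfrak r$ are pairwise coprime.

Let $B$ be the quaternion algebra over $k$ ramified exactly at $\mathfrak r$ and at the real places $2,\dots,d$. It exists because $d$ is even. Let $\mathcal O$ be a maximal $\mathbb Z_k$-order in $B$. It is arbitrary for now and will be chosen in Lemma 5.

The group $\mathcal O^1$ is a cocompact lattice in $\mathrm{SL}_2(\mathbb R)$. By the standard area formula [Vo, Chapter 39],
$$\operatorname{area}(\mathcal O^1\backslash\mathbb H^2)=\frac{8\pi\,\zeta_k(2)\,D^{3/2}}{(4\pi^2)^d}(\operatorname{Nm}\mathfrak r-1)\le D^{3/2},\tag{7}$$
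where we used $\zeta_k(2)\le\zeta(2)^d$. Define
$$\Gamma=\{\gamma\in\mathcal O^1:\ \gamma\equiv1\bmod q\mathfrak n_0,\quad \gamma\equiv\pm1\bmod\mathfrak n_i\ (1\le i\le\omega),\quad \gamma\equiv\pm1\bmod M\},$$
with independent signs. By Lemma 2, $\Gamma$ is normal in $\mathcal O^1$, of index
$$I\le2^{-\omega}\bigl(x(3M/2)^d\bigr)^3.\tag{8}$$

**Lemma 4.** Every $\gamma\in\Gamma\setminus\{1\}$ satisfies $|\operatorname{tr}\gamma|\ge x^2-2$.

*Proof.* Let $\tau=\operatorname{tr}\gamma$ and suppose $|\tau|<x^2-2$. Put
$$\tau^*=\begin{cases}2&\text{if }\gamma\equiv1\pmod M,\\ 2-x^2&\text{if }\gamma\equiv-1\pmod M.\end{cases}$$
We have $2-x^2\equiv-2\pmod{M^2}$ and $\tau^*\equiv2\pmod{q^2N^2}$. By Lemma 2(i),
$$y=\frac{\tau-\tau^*}{(qM)^2}=\frac{N^2(\tau-\tau^*)}{M^2x^2}$$
lies in $\mathbb Z_k$, and $u^2y\equiv\tau-2\pmod{N^2}$. By Lemma 2(i) again, $y$ satisfies the congruences in (2).

For $i\ge2$ the algebra $B$ is ramified at the $i$th place, so $|\tau_i|\le2$. Also $|\tau^*_i|\le2$ and $x_i\ge1$. Hence $|y_i|\le4N^2/M^2\le\rho N^2$. At the first place $|\tau-\tau^*|\le2x^2$, so $|y_1|\le\rho N^2$ as well.

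Proposition 3 gives $y=0$, that is, $\tau=\tau^*$. Since $|\tau|<x^2-2$, this forces $\tau=2$. Then $\operatorname{nrd}(\gamma-1)=0$, and $\gamma=1$ because $B$ is a division algebra. ∎

Thus all nontrivial elements of $\Gamma$ are hyperbolic, and $S=\Gamma\backslash\mathbb H^2$ is a closed orientable surface with fundamental group $\Gamma$. Let $g$ be its genus. By Gauss–Bonnet and (7),
$$g\le D^{3/2}I.\tag{9}$$
In particular $\log g=O(d)$. From (8), (9) and Proposition 3(a),
$$\frac{x}{g^{1/3}}\ge\frac{2^{\omega/3}}{D^{1/2}\,9^d\,2^{\omega/12}}\ge2^{0.24\omega}.\tag{10}$$

Define $\lambda>1$ by $\lambda+\lambda^{-1}=x$, so that $x/2<\lambda<x$. An element of trace $\pm(x^2-2)=\pm(\lambda^2+\lambda^{-2})$ has translation length $4\log\lambda$. By Lemma 4 and (10),
$$\operatorname{sys}(S)\ge4\log\lambda\ge\tfrac43\log g+\tfrac45\,\omega\log2.\tag{11}$$
Since $\omega\ge1000d\gg\log g$, this proves the systole bound in Theorem A. It also shows that $\operatorname{sys}(S)\to\infty$, and hence $g\to\infty$.

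### 4.2. Producing systoles

Let $L=k(\lambda)$ and $\theta=(\lambda-1)/M$. Over $k$, the element $\theta$ has trace $(x-2)/M$ and norm $(2-x)/M^2$. Both lie in $\mathbb Z_k$. So $A=\mathbb Z_k[\theta]$ is an order in $L$, with relative discriminant $(x^2-4)/M^2$.

Let $\phi:A\to\mathcal O$ be an embedding of $\mathbb Z_k$-algebras, and put
$$\gamma_\phi=-\phi(\lambda)^2=1-x\phi(\lambda).$$
Then $\gamma_\phi\in\mathcal O^1$ and $\gamma_\phi\equiv1\pmod x$. Since $\phi(\lambda)=1+M\phi(\theta)$, we also have $\gamma_\phi\equiv-1\pmod M$. So $\gamma_\phi\in\Gamma$. Its trace is $2-x^2$, so by Lemma 4 it represents a systole of $S$. Note that $\gamma_\phi$ determines $\phi$.

**Lemma 5.** The maximal order $\mathcal O$ can be chosen so that the number $W$ of $\mathcal O^\times$-conjugacy classes of embeddings $A\to\mathcal O$ satisfies
$$W\gg\frac{x}{d^2(8\pi M)^d}.$$

*Proof.* Write $h$ for class numbers and $R$ for regulators. Let $D_L$ be the absolute value of the discriminant of $L$, and let $\kappa_L$ be the residue of $\zeta_L$ at $1$.

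*Embeddings.* The field $L$ has two real places above the first place of $k$, and one complex place above each other real place. The prime $\mathfrak r$ is inert in $L$ and does not divide the discriminant of $A$. In particular, $L$ embeds in $B$.

Let $\mathfrak f\subset\mathbb Z_k$ be the conductor of $A$. The orders containing $A$ are $A_{\mathfrak c}=\mathbb Z_k+\mathfrak c\mathbb Z_L$, for $\mathfrak c\mid\mathfrak f$. Each embedding of $A$ in a maximal order is an optimal embedding of exactly one $A_{\mathfrak c}$.

We use two theorems of Eichler [Vo, §§28.5, 30.4, 30.5]. Let $\mathcal O_1,\dots,\mathcal O_H$ be the left orders of representatives of the right ideal classes of a maximal order of $B$.

- Since $B$ is split at a real place, $H$ is at most the narrow class number of $k$. Thus $H\le2^dh_k$.
- Summed over $i$, the number of $\mathcal O_i^\times$-classes of optimal embeddings $A_{\mathfrak c}\to\mathcal O_i$ equals $h(A_{\mathfrak c})$ times the product of the local embedding numbers. Here these numbers are $2$ at $\mathfrak r$ and $1$ at all other primes.

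Hence for some $\mathcal O=\mathcal O_i$,
$$W\ge\frac1{2^dh_k}\sum_{\mathfrak c\mid\mathfrak f}h(A_{\mathfrak c}).$$

*Class numbers of orders.* Each $A_{\mathfrak c}^\times$ contains $\mathbb Z_k^\times\lambda^{\mathbb Z}$. Let $U$ be the index of this group in $\mathbb Z_L^\times$. The unit $\lambda$ has absolute value $1$ at every complex place, and the only roots of unity in $L$ are $\pm1$. Computing the regulator of $\mathbb Z_k^\times\lambda^{\mathbb Z}$ with one real place omitted gives
$$UR_L=2^{d-1}R_k\log\lambda.$$
The class number formula for orders [Ne, I.12.12] gives
$$h(A_{\mathfrak c})=\frac{h_L}{[\mathbb Z_L^\times:A_{\mathfrak c}^\times]}\cdot\frac{|(\mathbb Z_L/\mathfrak c\mathbb Z_L)^\times|}{|(\mathbb Z_k/\mathfrak c)^\times|}\ge\frac{h_L}{U}\,|(\mathbb Z_k/\mathfrak c)^\times|.$$
Since $\sum_{\mathfrak c\mid\mathfrak f}|(\mathbb Z_k/\mathfrak c)^\times|=\operatorname{Nm}\mathfrak f$, the analytic class number formula now yields
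$$W\ge\frac{h_LR_L\operatorname{Nm}\mathfrak f}{2^{2d-1}h_kR_k\log\lambda}=\frac{\kappa_L\sqrt{D_L}\,\operatorname{Nm}\mathfrak f}{4^d(2\pi)^{d-1}h_kR_k\log\lambda}.\tag{12}$$

*Estimates.* First,
$$\sqrt{D_L}\,\operatorname{Nm}\mathfrak f=D\,M^{-d}\,|\operatorname{Nm}(x^2-4)|^{1/2}.$$
For $i\ge2$ we have $7/4\le4-x_i^2\le3$, so $x^2\le|\operatorname{Nm}(x^2-4)|\le3^dx^2$. Thus
$$\sqrt{D_L}\,\operatorname{Nm}\mathfrak f\ge DxM^{-d}\qquad\text{and}\qquad D_L^{1/(2d)}=O(1).$$

Second, Hecke's integral representation writes the completed zeta function of $k$, for real $\sigma>1$, as $2^{d-1}h_kR_k/(\sigma(\sigma-1))$ plus a positive term [La, Chapters XIII and XVI]. At $\sigma=2$ this gives $2^{d-2}h_kR_k\le D\pi^{-d}\zeta(2)^d$. Hence $h_kR_k\le D$.

Third, we use Stark's lower bound [St], stated explicitly in [GL]. If a number field $L$ is reached from $\mathbb Q$ by a tower of successively normal extensions, then
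$$\kappa_L\ge\frac{c}{[L:\mathbb Q]\,D_L^{1/[L:\mathbb Q]}}$$
with $c>0$ absolute. The tower $\mathbb Q\subset k\subset L$ qualifies, so $\kappa_L\gg1/d$.

Inserting these estimates and $\log\lambda=O(d)$ into (12) proves the lemma. ∎

### 4.3. Counting systoles

Take $\mathcal O$ as in Lemma 5. We obtain $W$ elements $\gamma_\phi$ that are pairwise non-conjugate in $\mathcal O^1$. Fix one of them, $\gamma$.

Its centralizer $Z$ in $\mathcal O^1$ has the form $\{\pm1\}\times\langle\gamma_0\rangle$, where $\gamma_0$ has an eigenvalue $\lambda_0>1$. The number
$$\operatorname{tr}\gamma_0-2=4\sinh^2(\tfrac12\log\lambda_0)$$
is a nonzero element of $\mathbb Z_k$ whose other conjugates have absolute value at most $4$. It is therefore at least $4^{1-d}$, which gives $\log\lambda_0\ge2^{-d}$. Hence
$$[Z:\langle\gamma\rangle]=\frac{4\log\lambda}{\log\lambda_0}\ll d\,2^d.$$

Since $\Gamma$ is normal, it contains the $\mathcal O^1$-conjugacy class of $\gamma$. This class splits into
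$$[\mathcal O^1:\Gamma Z]\ge\frac{I}{[Z:\langle\gamma\rangle]}$$
conjugacy classes of $\Gamma$. Nontrivial conjugacy classes of $\Gamma$ correspond bijectively to oriented closed geodesics of $S$. By (9) and Lemma 5,
$$\operatorname{Kiss}(S)\gg\frac{WI}{d\,2^d}\gg\frac{g\,x}{d^3D^{3/2}(16\pi M)^d}.$$

By Proposition 3(a),
$$D^{3/2}(16\pi M)^d\le2^{0.015\omega+9d+\omega/12}\le2^{0.11\omega}.$$
With (10), this gives
$$\operatorname{Kiss}(S)\gg d^{-3}\,2^{0.13\omega}\,g^{4/3}.$$
So $\operatorname{Kiss}(S)\ge2^{\omega/10}g^{4/3}$ for large $d$. Since $\omega\gg\log g$, this and (11) prove Theorem A. ∎

## 5. Proofs of Theorem B and Corollary C

There is an absolute constant $C_1$ such that $(128N^3)^dD\le e^{C_1d}$ for all the data supplied by Proposition 3. Given $\ell$ and $h$, put
$$a=\lceil h/4\rceil,\qquad z=\frac{(a-1)\log\ell}{2C_1}.$$
If $h$ exceeds an absolute constant, then $z\ge C_0$. Apply Proposition 3 with these $\ell$ and $z$. Then
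$$(128N^3)^dD\le\ell^{a-1}\qquad\text{and}\qquad\omega\gg h\log\ell.\tag{13}$$

Fix a prime $\mathfrak l$ of $k$ above $\ell$, so that $k_{\mathfrak l}=\mathbb Q_\ell$. Consider the elements $x\in\mathfrak l^{-a}$ with
$$v_{\mathfrak l}(x)=-a,\qquad x\equiv Nu\pmod{N^3},$$
where the congruence is taken in $\mathbb Z_k[\mathfrak l^{-1}]$. This set contains a coset of $N^3\mathfrak l^{1-a}$. By (13) and Lemma 1, it meets every box of volume at least $1$. So we may choose such an $x$ with
$$2\rho^{-1/2}\le x_i\le4\rho^{-1/2}\qquad(1\le i\le d).$$
Write $x\mathfrak l^a=N\mathfrak q$. The ideal $\mathfrak q$ is integral and prime to $N\mathfrak l$.

Let $B$ be the quaternion algebra over $k$ ramified exactly at the $d$ real places. Let $\mathcal O$ be a maximal $\mathbb Z_k[\mathfrak l^{-1}]$-order in $B$. The group $\mathcal O^1\subset\mathrm{SL}_2(\mathbb Q_\ell)$ acts on the $(\ell+1)$-regular Bruhat–Tits tree $\mathcal T$, preserving its bipartition. The mass formula for the norm-one group, together with strong approximation [Vo, Chapters 26, 28 and 29], gives
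$$\sum_{v\in\mathcal O^1\backslash\mathcal T}\frac1{|\operatorname{Stab}(v)|}=\frac{2\,\zeta_k(2)\,D^{3/2}}{(4\pi^2)^d}\le D^{3/2},\tag{14}$$
where the sum is over orbits of vertices. Define
$$\Gamma=\{\gamma\in\mathcal O^1:\ \gamma\equiv1\bmod\mathfrak q\mathfrak n_0,\quad\gamma\equiv\pm1\bmod\mathfrak n_i\ (1\le i\le\omega)\}.$$
By Lemma 2, its index is at most
$$2^{-\omega}(4\rho^{-1/2})^{3d}\ell^{3a}=2^{6d-3\omega/4}\,\ell^{3a}.\tag{15}$$

Suppose $\gamma\in\Gamma$ has trace $\tau$ with $v_{\mathfrak l}(\tau)\ge-2a$. Put $y=N^2(\tau-2)/x^2$. This element is integral at $\mathfrak l$ by assumption, and at all other primes by Lemma 2(i).

We have $u^2y\equiv\tau-2\pmod{N^2}$, so $y$ satisfies the congruences in (2). Since $|\tau_i|\le2$ at every real place, we also have $\|y\|_\infty\le\rho N^2$. Proposition 3 gives $\tau=2$, and hence $\gamma=1$.

Every nontrivial element of $\Gamma$ therefore has trace of valuation at most $-2a-1$. An element of $\mathrm{SL}_2(\mathbb Q_\ell)$ whose trace has valuation $-j<0$ moves every vertex of $\mathcal T$ by at least $2j$. So $\Gamma$ acts freely, and $\Gamma\backslash\mathcal T$ is an $(\ell+1)$-regular bipartite graph of girth at least $4a+2\ge h$.

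By (14), (15) and Proposition 3(a), its number of vertices is at most
$$D^{3/2}\,2^{6d-3\omega/4}\,\ell^{3a}\le2^{-\omega/2}\,\ell^{3h/4+3}.$$
By (13), this is at most $\ell^{(3/4-\varepsilon)h}$ for $h\ge h_0$, with $\varepsilon$ and $h_0$ absolute. This proves Theorem B. ∎

*Proof of Corollary C.* For part 1, fix $\ell$ and let $h\to\infty$.

For part 2, put $h=2j+1$ and $Y=v^{1/((3/4-\varepsilon)h)}$, with $\varepsilon$ from Theorem B. For large $v$, choose a prime $\ell\in[Y/2,Y]$. The graph of Theorem B has at most $v$ vertices, so disjoint copies of it can cover at least half of a set of $v$ vertices. The resulting graph has girth greater than $2j$ and at least $vY/8$ edges. For all large $j$,
$$\frac1{(3/4-\varepsilon)(2j+1)}>\frac{2/3+\varepsilon/2}{j}.$$
The claim follows, with $\varepsilon/2$ in place of $\varepsilon$, once $v$ is large in terms of $j$. ∎
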